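\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[text={6.3in, 8.5in}, centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main result}
\newtheorem{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Absence of global minimizers]{Absence of global minimizers for a random Hamilton-Jacobi equation in the whole space}
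\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R60; 60K35, 37L55, 82B44}

\begin{abstract}
We study the Hamilton-Jacobi equation on $\R^d$ with Poissonian forcing. We prove that, in every dimension, almost surely there is no global (bi-infinite) minimizer in any direction, for a class of weight distributions containing all power laws of sufficiently large exponent and some laws with all moments finite. For $d=1$ only a moment bound is needed. Both statements follow from a general criterion: if global minimizers exist, then the fluctuations of the action over time $t$ are at most $\exp((\log t)^{1/2+o(1)})$. For light-tailed weights and $d\ge2$, our conclusion is conditional on the fluctuations being larger than this. Earlier results of this kind were planar, or relied on unproved concentration hypotheses.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

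We consider the randomly forced inviscid Burgers equation
\[
\partial_t u+(u\cdot\nabla)u=-\nabla F^\omega(x,t),\qquad x\in\R^d,\ t\in\R .
\]
Its gradient solutions $u=\nabla\phi$ are described by the Hamilton-Jacobi equation
\begin{equation}\label{eq:hj}
\partial_t\phi+\tfrac12|\nabla\phi|^2+F^\omega(x,t)=0,
\end{equation}
and hence by the curves minimizing the action $\int\frac12|\dot\gamma|^2-F^\omega(\gamma,t)\,dt$. A \emph{global minimizer} is a curve $\gamma:\R\to\R^d$ which minimizes the action between any two of its points.

When the forcing is periodic in space, the global minimizer organizes the whole theory. For each mean velocity it exists, is unique and is hyperbolic, and the stationary solution near it is given by its unstable manifold. This is due to E, Khanin, Mazel and Sinai \cite{EKMS} for $d=1$, and to Iturriaga and Khanin \cite{IK} and Khanin and Zhang \cite{KZ} in higher dimensions.

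For translation invariant forcing on the whole space the opposite picture is expected: there should be no global minimizer at all, so that every characteristic is eventually absorbed by a shock. See the remarks in \cite{BoK}, and \cite{BaK} for the conjectural theory in this setting. This is the Lagrangian form of Furstenberg's question on bigeodesics in first passage percolation \cite{Kes,ADH}. A main difficulty is that the direction of a global minimizer may depend on the forcing, so it is not enough to exclude each fixed direction, as is done for instance in \cite{LN}.

In the plane, which corresponds to $d=1$, bigeodesics were excluded for exponential last passage percolation by Basu, Hoffman and Sly \cite{BHS} and by Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. The recent preprint \cite{OAI} treats planar first passage percolation with general weights. In higher dimensions the closest result is that of Alexander \cite{Ale23}. He excludes bigeodesics assuming curvature of the limit shape, exponential concentration of the passage time on the scale of its standard deviation, and regular power-like growth of this scale. To our knowledge, these hypotheses have not been verified for any model with $d\ge2$, and no unconditional result is available there.

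We work with the Poissonian forcing of Bakhtin, Cator and Khanin \cite{BCK}, allowing any dimension and random weights. In informal terms our result is as follows (the precise statements are Main Theorems~\ref{criterion} and \ref{unconditional}).

\begin{main}
In every dimension, global minimizers do not exist unless the fluctuations of the action grow more slowly than any power of time. In particular, they do not exist when the weights have a power tail, however large its exponent.
\end{main}

Power tails with a large exponent are expected to produce the same large scale behaviour as bounded weights \cite{BBP}. Accordingly, the proof does not assume that a few large weights dominate the action. The tail is used once, at the end, to rule out very small fluctuations.

\begin{remark}
We do not prove the required lower bound on fluctuations for bounded or exponentially decaying weights when $d\ge2$. For these weights the problem is reduced to that bound, but not settled. Smooth potentials are not covered either, since we use that minimizers meet exactly at the points of the forcing.
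\end{remark}

The starting point is a counting heuristic attributed to Newman, which also underlies \cite{BHS,Ale23}. If the action fluctuates by $\delta$ over time $\tau$, then minimizers wander by $R=\sqrt{\tau\delta}$. There are $(\tau/R)^d$ distinguishable directions of bounded slope, and each should carry a bounded number of minimizers per volume $R^d$. The total density is then $(\tau/R^2)^d=\delta^{-d}$. As in those papers, the number of \emph{disjoint} minimizers is bounded by the BK inequality.

Three further ingredients make the count work without any concentration hypothesis. First, only one tail of the action has to be small, and we derive this from its $L^1$ norm. The derivation uses linear perturbations of the variational problem, in the spirit of the duality argument of \cite{KZ}. Second, the other tail, which may be heavy, is absorbed by counting unusually favourable segments on a coarser grid. Third, many minimizers may cross pairwise without any two being disjoint and without passing through a common point. We deal with this by using the integrality of minimum cost flows.

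The paper is organized as follows. Section~\ref{sec:main} contains the model and the main theorems. In Section~\ref{sec:action} we set up the variational problem and state four estimates, whose proofs are postponed. In Section~\ref{sec:scale} we select a time scale, and in Section~\ref{sec:channels} we show that on this scale curves of low action must share points. Main Theorem~\ref{criterion} is proved in Section~\ref{sec:absence} and Main Theorem~\ref{unconditional} in Section~\ref{sec:lower}. The last three sections prove the postponed estimates.

\section{Formulation of the main results}
\label{sec:main}

Let $d\ge1$. Let $\Pi$ be a Poisson process of unit intensity on $\R\times\R^d$, whose points carry independent, identically distributed weights $w>0$. Formally, $F^\omega$ is the sum of point potentials of these strengths. For an absolutely continuous curve $\gamma:[s,t]\to\R^d$, let $w(\gamma)$ be the total weight of the points of $\Pi$ of the form $(r,\gamma(r))$, $s<r\le t$. The action and the minimal action are
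\[
\cA(\gamma)=\frac12\int_s^t|\dot\gamma|^2-w(\gamma),\qquad
A(z,z')=\inf\cA(\gamma),
\]
where the infimum is over curves of finite kinetic energy from $z=(s,x)$ to $z'=(t,y)$. A curve defined on an interval is a \emph{minimizer} if its restriction to each compact subinterval attains this infimum. It is a \emph{global minimizer} if the interval is $\R$. We work on a complete probability space and always assume the following.
\begin{itemize}
\item[] \emph{Assumption 1.} $\E w^p<\infty$ for some $p>3d+2$.
\end{itemize}

Write $A_t=A((0,0),(t,0))$. By subadditivity and Proposition~\ref{apriori} below,
\[
\mu=-\lim_{t\to\infty}\frac{\E A_t}{t}=-\inf_{t>0}\frac{\E A_t}{t}
\]
is finite and nonnegative. We set
\[
X_t=A_t+\mu t,\qquad \chi=\limsup_{t\to\infty}\frac{\log(1+\E|X_t|)}{\log t}.
\]
Thus $X_t$ includes both the random and the nonrandom fluctuations of the action.

Let $\II=[0,1)^d$. Minimizers are polygonal (Lemma~\ref{basic}), so they have one-sided velocities. Denote by $\cE_T$ the event that some minimizer $\gamma$ on $[-T,T]$ satisfies $\gamma(0)\in\II$ and $\dot\gamma(0+)\in\II$. No condition is imposed on its endpoints.

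\begin{mainthm}\label{criterion}
Let $d\ge1$ and let Assumption 1 hold.
\begin{enumerate}
\item Suppose that, for some $\theta>\frac12$,
\begin{equation}\label{eq:hyp}
\limsup_{t\to\infty}\ \exp\big(-(\log t)^\theta\big)\,\E|X_t|=\infty .
\end{equation}
Then almost surely there is no global minimizer.
\item If $\chi>0$, then \eqref{eq:hyp} holds, and moreover
\[
\liminf_{T\to\infty}\frac{\log\Prob(\cE_T)}{\log T}\le-d\chi .
\]
\end{enumerate}
\end{mainthm}

The first conclusion covers all directions at once, and also curves without an asymptotic direction. The exponent $d\chi$ in the second is the one predicted by the heuristic count. Note that \eqref{eq:hyp} concerns only a sequence of times.

Our second theorem gives cases in which \eqref{eq:hyp} can be verified.
\begin{itemize}
\item[] \emph{Assumption 2.} There are $a<2$ and arbitrarily large $s$ with
\[
\Prob(w>s)\ge\exp\big(-(\log s)^a\big).
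\]
\end{itemize}

\begin{mainthm}\label{unconditional}
Let Assumption 1 hold. Almost surely there is no global minimizer in each of the following cases:
\begin{enumerate}
\item $d\ge1$ is arbitrary and Assumption 2 holds;
\item $d=1$.
\end{enumerate}
\end{mainthm}

\begin{remark}
Assumption 2 holds whenever some moment of $w$ is infinite. It also holds for laws with all moments finite, such as $\Prob(w>s)=\exp(-(\log s)^{3/2})$, $s\ge1$. The second case includes the model of \cite{BCK} with unit weights.
\end{remark}

\section{The action and the minimizers}
\label{sec:action}

Constants $c,C>0$ may change from line to line and depend only on $d$, on the law of $w$ and on fixed exponents. For $i\in\{0,1,2\}$, let $w_i(\gamma)$ be the sum of $w^i$ over the points collected by $\gamma$. Thus $w_1(\gamma)=w(\gamma)$, and $w_0(\gamma)$ is the number of points.

\begin{proposition}\label{apriori}
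Let $q=1+d/2$ and $i\in\{0,1,2\}$. For all $t>0$, the variable
\[
\Xi^i_t=\sup\Big\{w_i(\gamma)-\frac18\int_0^t|\dot\gamma|^2:\ \gamma:[0,t]\to\R^d,\ \gamma(0)=0\Big\}
\]
satisfies $\|\Xi^i_t\|_{L^q}\le Ct$.
\end{proposition}

\begin{lemma}\label{basic}
Almost surely, the following hold.
\begin{enumerate}
\item Any two space-time points with different times are joined by a minimizer. Minimizers are polygonal, with locally finitely many vertices, all belonging to $\Pi$.
\item Two minimizers passing through the same two points of $\Pi$ coincide between them.
\end{enumerate}
Moreover, the minimizer $\gamma$ from $(0,0)$ to $(t,0)$ is almost surely unique, and
\begin{equation}\label{eq:energy}
\E\Big(\int_0^t|\dot\gamma|^2+w_0(\gamma)+w_2(\gamma)\Big)\le Ct .
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{apriori} at all integer starting points and for all integer durations. It follows that curves with given endpoints and bounded action have bounded kinetic energy. They stay in a bounded region, which contains finitely many points of $\Pi$. Straightening a curve between the points it collects lowers its action, and (1) follows.

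Consider two different chains of points with the same endpoints. Some point belongs to only one of them, and the difference of their actions is a nonconstant polynomial in its position. By the Mecke formula, almost surely no two such chains have equal action. This gives both uniqueness statements.

Finally, $\cA(\gamma)\le0$ for the minimizer from $(0,0)$ to $(t,0)$. Hence $\frac38\int|\dot\gamma|^2\le\Xi^1_t$, and \eqref{eq:energy} follows from Proposition~\ref{apriori}.
\end{proof}

For any continuous $f:\R\to\R^d$, the map
\begin{equation}\label{eq:shear}
(t,x)\mapsto(t,x+f(t))
\end{equation}
preserves the law of $\Pi$. When $f$ is affine it maps minimizers to minimizers, and we call it a \emph{shear}.

For a curve $\gamma$ on $[s,t]$, let $\bar v(\gamma)=(\gamma(t)-\gamma(s))/(t-s)$ be its \emph{chord velocity}. Define
\[
X^v(\gamma)=\frac12\int_s^t|\dot\gamma-v|^2-w(\gamma)+\mu(t-s),\qquad X(\gamma)=X^{\bar v(\gamma)}(\gamma).
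\]
We call $X(\gamma)$ the \emph{excess} of $\gamma$. It is invariant under shears. The functional $X^v$ is additive under concatenation, and
\begin{equation}\label{eq:Xv}
X^v(\gamma)=X(\gamma)+\tfrac12(t-s)\,|\bar v(\gamma)-v|^2 .
\end{equation}
Consequently, if $\gamma$ is cut into pieces $\gamma_j$ of durations $\ell_j$, then
\begin{equation}\label{eq:bend}
X(\gamma)=\sum_j\Big(X(\gamma_j)+\tfrac12\ell_j\,|\bar v(\gamma_j)-\bar v(\gamma)|^2\Big).
\end{equation}

Let $X(z,z')$ be the excess of a minimizer from $z=(s,x)$ to $z'=(t,y)$. It is the least excess of a curve with these endpoints. For fixed $z,z'$ it has the law of $X_{t-s}$. Comparison with a straight segment shows that always $X(z,z')\le\mu(t-s)$.

We use the notation
\[
\delta(t)=1+\E X_t^+,\qquad \Delta(t)=\sup_{0<s\le t}\delta(s),\qquad M(t)=\Delta(t)\log^{12}t .
\]
Since $\E X_t\ge0$, we have
\begin{equation}\label{eq:L1}
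\E X_t^-\le\delta(t),\qquad \delta(t)-1\le\E|X_t|\le2\delta(t).
\end{equation}

The first of the remaining estimates is a crude upper bound on the fluctuations.

\begin{proposition}\label{rate}
Let $\beta_0=\frac{d+1}{d+2}$. Then $\Delta(t)\le Ct^{\beta_0}$ for $t\ge1$.
\end{proposition}

The next two express the wandering of a minimizer and the upper tail of the excess in terms of $\Delta$ alone.

\begin{proposition}\label{wander}
Let $\tau\ge2$ and $0<t\le\tau$. The minimizer $\gamma$ from $(0,0)$ to $(t,0)$ satisfies
\[
\E\max|\gamma|\le C\sqrt{t\Delta(\tau)}\,\log\tau .
\]
\end{proposition}

\begin{proposition}\label{uppertail}
Fix $B\ge1$. For all large $\tau$, with probability at least $1-e^{-c\log^2\tau}$, we have
\[
X(z,z')\le M(\tau)
\]
simultaneously for all $z=(s,x)$ and $z'=(t,y)$ in $[-\tau^B,\tau^B]^{1+d}$ with $0<t-s\le\tau$.
\end{proposition}

No comparable bound on the lower tail will be used. Proposition~\ref{apriori} is proved in Section~\ref{sec:apriori}, Proposition~\ref{rate} in Section~\ref{sec:rate}, and Propositions~\ref{wander} and \ref{uppertail} in Section~\ref{sec:tail}.

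\section{The choice of scale}
\label{sec:scale}

Fix $\beta\in(\beta_0,1)$. By a \emph{gauge} we mean one of the functions
\[
g(t)=\exp\big((\log t)^\theta\big),\quad\tfrac12<\theta<1,\qquad\text{or}\qquad g(t)=t^a,\quad0<a<\beta .
\]
We modify $g$ to be constant on an initial interval, so that $g\ge1$ is nondecreasing and $g(t)t^{-\beta}$ is nonincreasing on $(0,\infty)$. For large $\tau$, put
\[
k=\big\lceil e^{\sqrt{\log\tau}}\big\rceil,\qquad h=\tau/k .
\]
Then $k=g(\tau)^{o(1)}$. Both $k$ and $g(\tau)/g(3h)$ grow faster than any power of $\log\tau$. This is where the condition $\theta>\frac12$ enters.

\begin{proposition}\label{scale}
Let $g$ be a gauge such that $\delta(t)/g(t)$ is unbounded. There is a sequence of scales $\tau\to\infty$ along which, writing $\delta=\delta(\tau)$,
\begin{enumerate}
\item[(a)] $\delta\ge g(\tau)$ and $\Delta(\tau)\le2\delta$;
\item[(b)] $M(3h)=o(\delta)$;
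\item[(c)] $M(2k\tau)=o(k\delta)$;
\item[(d)] $\Prob(X_\tau>\delta/2)\ge1/(5\log^{12}\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $t_0$, let $\psi(t)=g(t)$ for $t\le t_0$ and $\psi(t)=g(t_0)(t/t_0)^\beta$ for $t\ge t_0$. Then $\psi/g$ is nondecreasing and $\psi(t)t^{-\beta}$ is nonincreasing. By Proposition~\ref{rate}, the ratio $\delta(\cdot)/\psi$ is bounded. Choose $\tau$ at which it is at least half its supremum. Then
\[
\frac{\delta(\tau)}{g(\tau)}\ge\frac{\delta(t_0)}{2g(t_0)},\qquad
\delta(t)\le2\delta(\tau)\frac{g(t)}{g(\tau)}\ \ (t\le\tau),\qquad
\delta(t)\le2\delta(\tau)\Big(\frac t\tau\Big)^\beta\ \ (t\ge\tau).
\]
Take $t_0$ along a sequence with $\delta(t_0)/g(t_0)\to\infty$. Since $\delta(\cdot)$ is bounded on bounded intervals, $\tau\to\infty$. The three inequalities give (a), (b) and (c).

Since $X_\tau\le\mu\tau$, Proposition~\ref{uppertail} gives
\[
\delta-1=\E X_\tau^+\le\delta/2+M(\tau)\,\Prob(X_\tau>\delta/2)+o(1).
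\]
As $M(\tau)\le2\delta\log^{12}\tau$, this proves (d).
\end{proof}

In Sections~\ref{sec:channels} and \ref{sec:absence}, $\tau$ is a large member of this sequence and $\delta=\delta(\tau)$. We fix the constants
\[
B=d^2+2d+2,\qquad N=\lceil\log^{15}\tau\rceil .
\]

\section{Curves of low action share points}
\label{sec:channels}

A \emph{step} is a time interval of length $h$, and a \emph{block} is a time interval of length $(k-2)h=\tau-2h$. A \emph{level} is a number $\sigma=2^j\delta\le\tau^B$, with $j\ge0$ an integer. Put
\[
R_\sigma=\tfrac1{10}\sqrt{h\sigma}.
\]

A \emph{channel} consists of a time interval $J=[s,t]$, a level $\sigma$, and a straight line in space-time called its \emph{axis}. The interval is either a step, with any level, or a block, with level $\sigma=\delta$. The \emph{threshold} of the channel is
\[
\vartheta=-\sigma\ \text{ for a step},\qquad \vartheta=\delta/8\ \text{ for a block}.
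\]
A minimizer $\gamma$ on $J$ \emph{belongs} to the channel if $X(\gamma)\le\vartheta$ and both $\gamma(s)$ and $\gamma(t)$ are within $R_\sigma$ of the position of the axis at the same time.

\begin{proposition}\label{hub}
For every channel there is a random integer $H\ge1$, depending only on the points of $\Pi$ with times in $J$, such that $\E H\le CN$ and the following holds with probability at least $1-e^{-c\log^3\tau}$. For every $n\ge1$ and every family of $n$ minimizers belonging to the channel (repetitions allowed), some point of $\Pi$ is collected by more than $n/H$ of them.
\end{proposition}

We use two classical facts.

\smallskip
\emph{The BK inequality} \cite{vdB}. Let $E$ be an increasing event for a marked Poisson process, which occurs exactly when some finite subconfiguration belongs to it. The probability that the process contains $N$ pairwise disjoint finite subconfigurations, each belonging to $E$, is at most $\Prob(E)^N$. (For an unbounded region this follows from the bounded case by monotone convergence.)

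\smallskip
\emph{Integrality of flows} \cite[Chapter 12]{Sch}. Consider a finite acyclic network with real edge costs and integer capacities at the vertices. If there is a flow of integer value $H$ from the source to the sink, then there is an integer flow of value $H$ whose cost is not larger. Such a flow is a sum of $H$ paths.

\begin{proof}[Proof of Proposition~\ref{hub}]
After a shear, the axis is $\{x=0\}$. Write $R=R_\sigma$. Call a curve on $J$ \emph{admissible} if both its endpoints lie in the ball $\{|x|\le R\}$. Let $Y$ be the infimum of $X^0(\gamma)$ over admissible curves. By \eqref{eq:Xv}, every member of the channel is admissible and satisfies
\begin{equation}\label{eq:member}
X^0(\gamma)\le\vartheta+\frac{2R^2}{h}=\vartheta+\frac\sigma{50}=:\vartheta_1 .
\end{equation}
Define
\[
\Lambda=(\vartheta_1-Y)^+,\qquad H=\big\lceil N(1+10\Lambda/\sigma)\big\rceil .
\]
Let $E$ be the event that some admissible curve has $X^0(\gamma)\le\vartheta_1+\sigma/10$.

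\emph{Step one: estimates for $E$ and $H$.} Let $X_*=X((s-h,0),(t+h,0))$. It has the law of $X_\tau$ for a block and of $X_{3h}$ for a step. Extend an admissible curve by minimizers to the points $(s-h,0)$ and $(t+h,0)$. By \eqref{eq:Xv},
\begin{equation}\label{eq:extend}
X_*\le Y+\frac{R^2}{h}+2Z=Y+\frac\sigma{100}+2Z,
\end{equation}
where $Z$ is the supremum of the excesses of all such connecting minimizers. We always have $Z\le\mu h$. By Proposition~\ref{uppertail} at scale $h$ and Proposition~\ref{scale}(b), we have $Z\le M(h)=o(\delta)$ outside an event of probability $e^{-c\log^2\tau}$.

Outside this event, $E$ implies $X_*\le\vartheta+\sigma/7$. For a block this gives $X_*\le\delta/2$, whose probability is bounded by Proposition~\ref{scale}(d). For a step it gives $X_*\le-6\delta/7$, which has probability $o(1)$ by \eqref{eq:L1}, Markov's inequality and Proposition~\ref{scale}(b). In both cases
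\begin{equation}\label{eq:PE}
\Prob(E)\le1-\frac1{6\log^{12}\tau}.
\end{equation}
Also, \eqref{eq:extend} gives
\[
\E\Lambda\le|\vartheta_1|+\E X_*^-+\frac\sigma{100}+2\E Z^+\le C\sigma .
\]
Hence $\E H\le CN$.

\emph{Step two: from a spread out family to disjoint curves.} Suppose that there are $n$ members of the channel such that each point of $\Pi$ is collected by at most $n/H$ of them. Form a network whose vertices are the initial points and the final points of these curves, together with the points of $\Pi$ that they collect. Its edges are the straight pieces of the curves between consecutive vertices, and the cost of an edge is its value of $X^0$. Join a source to all initial points, and all final points to a sink, at zero cost. Give capacity one to the points of $\Pi$ and capacity $H$ to the other vertices. The network is acyclic because time increases along edges.

Send the amount $H/n$ along each of the $n$ curves. This is a flow of value $H$ which respects the capacities, and by \eqref{eq:member} its cost is at most $H\vartheta_1$. By integrality there are $H$ admissible curves, collecting pairwise disjoint sets of points, whose average value of $X^0$ is at most $\vartheta_1$. They need not be minimizers.

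Each of them has $X^0\ge\vartheta_1-\Lambda$. If exactly $m$ of them have $X^0\le\vartheta_1+\sigma/10$, then
\[
-m\Lambda+(H-m)\frac\sigma{10}\le0,\qquad\text{so that}\qquad m\ge\frac{H}{1+10\Lambda/\sigma}\ge N .
\]
Thus the increasing event $E$ is realized by $N$ disjoint sets of points. By the BK inequality and \eqref{eq:PE}, this has probability at most $e^{-c\log^3\tau}$.
\end{proof}

The \emph{root} of a minimizer $\gamma$ defined near time $0$ is the pair $(\gamma(0),\dot\gamma(0+))$.

\begin{lemma}\label{pair}
Let two channels have intervals $J\subset[-T,0]$ and $J'\subset[0,T]$, and suppose that the conclusion of Proposition~\ref{hub} holds for them with the integers $H$ and $H'$. Then the minimizers on $[-T,T]$ whose restrictions to $J$ and $J'$ belong to these channels have at most $HH'$ distinct roots. Moreover, $\E(HH')\le CN^2$.
\end{lemma}

\begin{proof}
Take $n$ such minimizers with distinct roots. More than $n/H$ of them collect a common point during $J$. Among these, more than $n/(HH')$ also collect a common point during $J'$. By Lemma~\ref{basic}(2) the latter have the same root, so $n<HH'$. The last assertion holds because $H$ and $H'$ are independent.
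\end{proof}

\section{Absence of global minimizers}
\label{sec:absence}

Let $T=k(k-2)h\le k\tau$. Each of the two \emph{halves} $[-T,0]$ and $[0,T]$ is divided into $k$ consecutive blocks, and also into $k(k-2)$ consecutive steps. From now on, only these blocks and steps are considered. The goal of this section is the following estimate.

\begin{proposition}\label{density}
Along the scales of Proposition~\ref{scale},
\[
\Prob(\cE_T)\le k^{10d+7}\delta^{-d}+C\tau^{-d}.
\]
\end{proposition}

\begin{proof}[Proof of Main Theorem~\ref{criterion}]
Let $g$ be a gauge with $\delta(t)/g(t)$ unbounded. We have $\delta\ge g(\tau)$, $k=g(\tau)^{o(1)}$, $g(\tau)\le\tau$ and $g(T)\le k^\beta g(\tau)$. Hence Proposition~\ref{density} gives
\begin{equation}\label{eq:decay}
\Prob(\cE_T)\le g(T)^{-d+o(1)}
\end{equation}
along a sequence $T\to\infty$.

Under \eqref{eq:hyp} we may decrease $\theta$ to be less than one, and by \eqref{eq:L1} we may take $g(t)=\exp((\log t)^\theta)$. Then \eqref{eq:decay} shows that almost surely no global minimizer has its root in $\II\times\II$. Shears act on roots by translations of $\R^{2d}$, so the same is true for every integer translate of $\II\times\II$. This proves (1).

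If $\chi>0$, then \eqref{eq:hyp} clearly holds for any $\theta<1$. Since $\chi\le\beta_0$, we may take $g(t)=t^a$ for any $0<a<\chi$. Then \eqref{eq:decay} proves (2).
\end{proof}

In the rest of the section, all minimizers are defined on $[-T,T]$. For such a curve put $\bar v=\bar v(\gamma)$ and
\[
\cK(\gamma)=\int_{-T}^T|\dot\gamma-\bar v|^2 .
\]
Comparison with the straight segment gives
\begin{equation}\label{eq:K}
\cK(\gamma)\le2w(\gamma).
\end{equation}
We call $\gamma$ \emph{tame} if $w(\gamma)\le\tau^B$, and \emph{wild} otherwise.

\subsection*{Marking}
Let $\gamma$ be tame. In each half we try to mark an interval, and assign a level to it, by the following rule.
\begin{itemize}
\item If $X(\gamma|_J)\le-\delta$ for some step $J$ of this half, mark the earliest step with the least excess. Its level $\sigma$ is defined by $-2\sigma<X(\gamma|_J)\le-\sigma$. Tameness ensures that $\sigma\le\tau^B$.
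\item Otherwise, mark the earliest block $J$ of this half with $X(\gamma|_J)\le\delta/8$, if there is one. Its level is $\sigma=\delta$.
\end{itemize}
In either case, every step of this half has excess greater than $-2\sigma$.

If both halves have a marked interval, we call the one of smaller level the \emph{anchor}, choosing the left one in case of a tie. We let $a(\gamma)$ be the chord velocity of $\gamma$ on the anchor. If a half has no marked interval, we put $a(\gamma)=\bar v$. The marking is invariant under shears, and a shear of velocity $v$ adds $v$ to $a(\gamma)$. In all cases
\begin{equation}\label{eq:av}
h\,|a(\gamma)-\bar v|^2\le\cK(\gamma).
\end{equation}

Let $R=R_\delta$ and $Q=[0,\lfloor R\rfloor)^d$. By Proposition~\ref{rate}, $1\le R\le\tau$. Let $U$ be the event of Proposition~\ref{uppertail} at scale $2T$, with our value of $B$.

\begin{lemma}\label{count}
There is a deterministic set $\cP$ of at most $k^{9d+5}(\tau/R)^d$ pairs of channels, one channel in each half, with the following property. On $U$, every tame minimizer with $\gamma(0)\in Q$ and $a(\gamma)\in\II$ belongs, after restriction, to both channels of some pair in $\cP$.
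\end{lemma}

\begin{proof}
By \eqref{eq:K} and \eqref{eq:av}, such a minimizer stays within distance $\tau^B$ of the origin. On $U$, its excess on each half and on $[-T,T]$ is therefore at most $M(2T)=o(k\delta)$, by Proposition~\ref{scale}(c). Applying \eqref{eq:bend} to the $k$ blocks of a half, we find one with excess at most $\delta/8$. So both halves have a marked interval. Let $\sigma\le\sigma'$ be their levels, $\sigma$ being that of the anchor.

Now apply \eqref{eq:bend} to the steps of the half containing the anchor. There are at most $k^2$ of them, and each has excess greater than $-2\sigma$. If $v_j$ are their chord velocities and $v$ is the chord velocity of the half, then
\[
\tfrac12h\sum_j|v_j-v|^2\le k\delta+2k^2\sigma\le3k^2\sigma .
\]
The same argument applies to all the steps of $[-T,T]$, with $\sigma'$ in place of $\sigma$ and $5$ in place of $3$. Since $a(\gamma)$ is an average of some of the $v_j$, we obtain
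\begin{equation}\label{eq:velocities}
|v_j-a(\gamma)|\le
\begin{cases}
CkR_\sigma/h&\text{for the steps in the half of the anchor},\\
CkR_{\sigma'}/h&\text{for all steps}.
\end{cases}
\end{equation}

To a marked interval $[s,t]$ of level $\rho\in\{\sigma,\sigma'\}$ we associate a channel as follows. Take the line through $(s,\gamma(s))$ and $(t,\gamma(t))$, and round its positions at the times $s-h$ and $t+h$ to the lattice $(R_\rho/\sqrt d)\Z^d$. The axis is the line through the two rounded points. The restriction of $\gamma$ belongs to this channel.

We count the possibilities. There are at most $Ck^4\log^2\tau$ choices for the two intervals and their levels. Fix them, and consider the channel of the anchor. The difference of its two lattice points is within $R_\sigma$ of $(t-s+2h)a(\gamma)$. Since $a(\gamma)\in\II$ and $t-s+2h\le\tau$, there are at most
\[
C(1+\tau/R_\sigma)^d\le C(\tau/R)^d
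\]
choices for this difference. The velocity of the axis differs from $a(\gamma)$ by at most $R_\sigma/h$, and $T\le k^2h$. By the first line of \eqref{eq:velocities}, the axis therefore passes within $Ck^3R_\sigma$ of $Q$ at time zero. Given the difference, this leaves at most $Ck^{3d}$ choices for the axis.

By the second line of \eqref{eq:velocities}, the two lattice points of the other channel are within $Ck^3R_{\sigma'}$ of the axis of the anchor. Their lattice has mesh $R_{\sigma'}/\sqrt d$, so there are at most $Ck^{6d}$ choices for them. Multiplying these bounds proves the lemma.
\end{proof}

The point of the last paragraph is that a very favourable step may bend the minimizer a great deal, but its channel is wider in the same proportion.

\subsection*{Transport in the velocity variable}
Lemma~\ref{count} normalizes $a(\gamma)$, whereas $\cE_T$ normalizes $\dot\gamma(0+)$. Shear invariance allows us to pass from one to the other.

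Let $\cG$ be a family of minimizers defined by a condition invariant under shears. Let $b(\gamma)\in\R^d$ be a quantity to which a shear of velocity $v$ adds $v$. Denote by $n(\cG,b)$ the number of $i\in\Z^d$ for which some $\gamma\in\cG$ has
\[
\gamma(0)\in\II,\qquad b(\gamma)\in\II,\qquad\dot\gamma(0+)\in i+\II .
\]
Split according to the integer cube containing $b(\gamma)$, and shear that cube to $\II$. This gives
\begin{align}
&\Prob(\text{some }\gamma\in\cG\text{ has its root in }\II\times\II)\notag\\
&\quad\le\sum_{i\in\Z^d}\Prob\big(\exists\gamma\in\cG:\ \gamma(0)\in\II,\ b(\gamma)\in\II,\ \dot\gamma(0+)\in-i+\II\big)=\E\,n(\cG,b).\label{eq:transport}
\end{align}

\begin{proof}[Proof of Proposition~\ref{density}]
Let $\eta=\tau^{-d}$. Outside an event of probability $2^d\eta$, there is no point of $\Pi$ in $[0,\eta]\times[0,2]^d$. In that case every minimizer with root in $\II\times\II$ is affine on $[0,\eta]$. Let $\cG_{\rm w}$ and $\cG_{\rm t}$ be the families of wild and of tame minimizers that are affine on $[0,\eta]$. Their members satisfy
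\begin{equation}\label{eq:root}
\eta\,|\dot\gamma(0+)-\bar v|^2\le\cK(\gamma)\le2w(\gamma).
\end{equation}
By \eqref{eq:transport},
\begin{equation}\label{eq:split}
\Prob(\cE_T)\le2^d\tau^{-d}+\E\,n(\cG_{\rm w},\bar v)+\E\,n(\cG_{\rm t},a).
\end{equation}

\emph{Wild minimizers.} Let $\Xi$ be $T$ plus the supremum of $w(\gamma)-\frac18\int|\dot\gamma|^2$ over all curves on $[-T,T]$ with $\gamma(0)\in\II$. Join $(0,\gamma(0))$ to $(\mp1,0)$ by straight segments, and apply Proposition~\ref{apriori} forward and backward in time. This gives $\|\Xi\|_{L^q}\le CT$.

If $\gamma$ is a minimizer with $\gamma(0)\in\II$ and $\bar v\in\II$, then $\int|\dot\gamma|^2\le2w(\gamma)+2dT$, and hence $w(\gamma)\le C\Xi$. By \eqref{eq:root},
\[
n(\cG_{\rm w},\bar v)\le C(\Xi/\eta)^{d/2}\,\mathbf 1_{\{C\Xi\ge\tau^B\}}.
\]
Since $q=1+d/2$ and $T=\tau^{1+o(1)}$, our choice of $B$ gives
\begin{equation}\label{eq:wild}
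\E\,n(\cG_{\rm w},\bar v)\le C\eta^{-d/2}\,T^{1+d/2}\,\tau^{-B}\le\tau^{-d}.
\end{equation}

\emph{Tame minimizers.} Let $U'$ be the event that $U$ holds and that the conclusion of Proposition~\ref{hub} holds for all channels occurring in $\cP$. Since $|\cP|\le\tau^C$, the complement of $U'$ has probability at most $e^{-c\log^2\tau}$.

For each unit cube $x+\II\subset Q$, $x\in\Z^d$, define $n_x$ in the same way as $n(\cG_{\rm t},a)$, with the condition $\gamma(0)\in x+\II$. These variables have the same law. By \eqref{eq:av} and \eqref{eq:root}, we always have $n_x\le\tau^C$. The sum $\sum_xn_x$ is at most the number of distinct roots of tame minimizers with $\gamma(0)\in Q$ and $a(\gamma)\in\II$. On $U'$, by Lemmas~\ref{count} and \ref{pair}, this number is at most $\sum_{\cP}HH'$. Therefore
\[
\E\,n(\cG_{\rm t},a)\le\frac{CN^2|\cP|}{\lfloor R\rfloor^d}+\tau^Ce^{-c\log^2\tau}
\le k^{9d+6}\Big(\frac\tau{R^2}\Big)^d+\tau^{-d}.
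\]
Finally, $\tau/R^2=100k/\delta$. Together with \eqref{eq:split} and \eqref{eq:wild}, this proves the proposition.
\end{proof}

\section{Lower bounds for the fluctuations}
\label{sec:lower}

We prove Main Theorem~\ref{unconditional} by verifying \eqref{eq:hyp}. By \eqref{eq:L1} and the definition of $\Delta$, it is enough to find $\theta\in(\frac12,1)$ such that $\Delta(t)\exp(-(\log t)^\theta)$ is unbounded.

\begin{proof}[Proof of Main Theorem~\ref{unconditional}(1)]
We may assume that $1<a<2$. Take a large $s$ as in Assumption 2, and put $t=\exp((\log s)^a)$. With probability at least $c$, some point $(r,y)\in\Pi$ with $t/3\le r\le2t/3$ and $|y|\le1$ has weight greater than $s$.

Follow a minimizer from $(0,0)$ to $(r-1,0)$, go straight to $(r,y)$ and then to $(r+1,0)$, and follow a minimizer to $(t,0)$. On the event of Proposition~\ref{uppertail}, this shows that
\[
X_t\le2M(t)+2\mu+1-s .
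\]
Hence either $M(t)\ge s/4$ or $\E|X_t|\ge cs$. In both cases
\[
\Delta(t)\ge\frac{cs}{\log^{12}t}=\frac{c\,\exp((\log t)^{1/a})}{\log^{12}t}.
\]
Any $\theta\in(\frac12,\frac1a)$ has the required property.
\end{proof}

The planar case is the familiar perturbation argument of Newman and Piza \cite{NP} and W\"uthrich \cite{Wut}, combined with Proposition~\ref{wander}.

\begin{proof}[Proof of Main Theorem~\ref{unconditional}(2)]
Let $d=1$, let $t$ be large, and let $\gamma$ be the minimizer from $(0,0)$ to $(t,0)$. Put $W=C_1\sqrt{t\Delta(t)}\log t$. If $C_1$ is large, then by Proposition~\ref{wander}, \eqref{eq:energy} and \eqref{eq:L1}, with probability at least $0.7$ we have
\begin{equation}\label{eq:typical}
\max|\gamma|\le W,\qquad w_0(\gamma)\le C_1t,\qquad|X_t|\le20\Delta(t).
\end{equation}

Add to $\Pi$ an independent marked Poisson process of intensity $\varepsilon=c_1(tW)^{-1/2}$ on $[0,t]\times[-W-1,W+1]$. If $c_1$ is small, the law of the process changes by at most $0.1$ in total variation. So the new value $X_t'$ satisfies $|X'_t|\le20\Delta(t)$ with probability at least $0.8$. By Proposition~\ref{rate}, $W=o(t)$, and hence $\varepsilon t\to\infty$.

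Divide $[0,t]$ into intervals of length $\ell=1/(4C_1)$. On the event \eqref{eq:typical}, $\gamma$ collects no point, and so is affine, in at least half of them. Choose $w_*>0$ with $\Prob(w\ge w_*)\ge\frac12$, and $0<\rho\le1$ with $3\rho^2/\ell\le w_*/2$. Suppose that an added point of weight at least $w_*$ lies in the middle third of such an interval, within distance $\rho$ of $\gamma$. Then $\gamma$ can be changed inside this interval so as to collect the point, with a net gain of at least $w_*/2$.

Given $\Pi$, such points occur independently in the different intervals, each time with probability at least $c\varepsilon$. Thus $X_t'\le X_t-c\varepsilon t$ with conditional probability tending to one. With positive probability all the above events occur together, and so
\[
40\Delta(t)\ge c\varepsilon t\ge c\sqrt{t/W}.
\]
By the definition of $W$, this gives $\Delta(t)\ge ct^{1/5}(\log t)^{-2/5}$.
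\end{proof}

\section{The a priori bound}
\label{sec:apriori}

We prove Proposition~\ref{apriori} by splitting the weights into layers, as for greedy lattice animals \cite{CGGK}.

\begin{proof}[Proof of Proposition~\ref{apriori}]
First consider an unmarked Poisson process of intensity $\lambda$. Let $Z(\lambda,\kappa)\ge0$ be the supremum, over curves on $[0,t]$ starting at the origin, of the number of collected points minus $\kappa\int|\dot\gamma|^2$. We bound $e^Z$ by a sum over chains of points. The Mecke formula, a Gaussian integral and the Dirichlet integral give
\[
\E e^{Z}-1\le\sum_{n\ge1}(e\lambda)^n\int_{\substack{t_j>0\\ t_1+\dots+t_n\le t}}\prod_{j=1}^n\Big(\frac{\pi t_j}\kappa\Big)^{d/2}dt_1\cdots dt_n
=\sum_{n\ge1}\frac{y^n}{\Gamma(nq+1)},
\]
where $y=C\lambda\kappa^{-d/2}t^q$.

If $y\le1$, the sum is at most $Cy$, and we use $Z^q\le C(e^Z-1)$. If $y\ge1$, the sum is at most $Ce^{2y^{1/q}}$, so that $\Prob(Z>2y^{1/q}+r)\le Ce^{-r}$. In both cases
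\begin{equation}\label{eq:Z}
\|Z(\lambda,\kappa)\|_{L^q}\le Cy^{1/q}=Ct\,(\lambda\kappa^{-d/2})^{1/q}.
\end{equation}

Let $\Pi_0=\Pi$, and for $j\ge1$ let $\Pi_j$ consist of the points with $w^i>2^{j-1}$. By Assumption 1, its intensity satisfies $\lambda_j\le C2^{-jp/2}$. At each point, $w^i\le\sum_j2^j\mathbf 1_{\Pi_j}$. Since $\sum_{j\ge0}2^{-j-4}=\frac18$, we have
\[
\Xi^i_t\le\sum_{j\ge0}2^jZ_j,
\]
where $Z_j$ is the variable $Z(\lambda_j,2^{-2j-4})$ for $\Pi_j$. By \eqref{eq:Z},
\[
\|\Xi^i_t\|_{L^q}\le Ct\sum_{j\ge0}2^j\,2^{-j(p/2-d)/q}.
\]
The series converges because $p>2d+2q=3d+2$.
\end{proof}

\section{A rate of convergence}
\label{sec:rate}

The proof of Proposition~\ref{rate} is a doubling argument of the kind used in \cite{Ale97,HN}. Only a variance bound is needed.

\begin{proof}[Proof of Proposition~\ref{rate}]
The Poincar\'e inequality for Poisson processes \cite[Chapter 18]{LP}, combined with the Mecke formula, states that an integrable functional $F$ satisfies
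\[
\Var F\le\E\sum_{z\in\Pi}\big(F(\Pi)-F(\Pi\setminus\{z\})\big)^2 .
\]
Removing a point changes $A_t$ only if the point lies on the minimizer, and then by at most its weight. By \eqref{eq:energy},
\begin{equation}\label{eq:var}
\Var X_t\le Ct .
\end{equation}
It remains to show that $D(t)=\E X_t\ge0$ satisfies $D(t)\le Ct^{\beta_0}$ for large $t$.

Let $u$ be large, $r=u^{\beta_0}$ and $t=u-r$. Let $\gamma$ be the minimizer from $(0,0)$ to $(2t,0)$, and let $\gamma_1,\gamma_2$ be its two halves. By \eqref{eq:bend},
\[
X_{2t}\ge X(\gamma_1)+X(\gamma_2).
\]
Put $v=\gamma(t)/t$, and let $y$ be a point of $r\Z^d$ nearest to $uv$. Extend $\gamma_1$ by a straight segment to $(u,y)$. Evaluating $X^v$ on the extended curve and using \eqref{eq:Xv}, we get
\[
X((0,0),(u,y))\le X(\gamma_1)+Cr .
\]
Symmetrically, $X((2t-u,y),(2t,0))\le X(\gamma_2)+Cr$.

For suitable constants, each of the following three events has probability at least $0.9$.
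\begin{itemize}
\item $|y|\le Cu$. This follows from \eqref{eq:energy}.
\item $X_{2t}\le D(2t)+C\sqrt u$. This follows from \eqref{eq:var}.
\item For all the $O((u/r)^d)$ points $y'\in r\Z^d$ with $|y'|\le Cu$, both $X((0,0),(u,y'))$ and $X((2t-u,y'),(2t,0))$ are at least $D(u)-C'\sqrt u\,(u/r)^{d/2}$. This follows from \eqref{eq:var}, Chebyshev's inequality and a union bound.
\end{itemize}
The three events can therefore occur together. Since $\sqrt u\,(u/r)^{d/2}=u^{\beta_0}$, we conclude that $2D(u)\le D(2t)+Cu^{\beta_0}$. With $u'=2t\in[\frac32u,2u]$, this gives
\[
\frac{D(u)}u\le\frac{D(u')}{u'}+Cu^{\beta_0-1}.
\]
Iterate this inequality. The errors form a geometrically decaying series, and $D(u)/u\to0$ by the definition of $\mu$. Hence $D(u)\le Cu^{\beta_0}$.
\end{proof}

\section{Wandering and the upper tail}
\label{sec:tail}

\begin{proof}[Proof of Proposition~\ref{wander}]
Write $\Delta=\Delta(\tau)$. It is enough to bound one coordinate of $\gamma$, say $\gamma^1=\gamma\cdot\mathbf e$. Expand it as
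\[
\gamma^1=\sum_{j\ge1}a_j\varphi_j,\qquad\varphi_j(s)=\sqrt{2/t}\,\sin(\pi js/t).
\]
Then $\int|\dot\gamma^1|^2=\sum_j\lambda_ja_j^2$, with $\lambda_j=(\pi j/t)^2$.

For $u>0$, let $\Pi^\pm$ be the images of $\Pi$ under the maps \eqref{eq:shear} with $f=\pm u\varphi_j\mathbf e$. They have the law of $\Pi$. The curve $\gamma\pm u\varphi_j\mathbf e$ has the same endpoints as $\gamma$, and it collects in $\Pi^\pm$ the weight that $\gamma$ collects in $\Pi$. Therefore
\[
X_t(\Pi^\pm)\le X_t(\Pi)\pm u\lambda_ja_j+\tfrac12u^2\lambda_j .
\]
Choosing the appropriate sign,
\[
u\lambda_j|a_j|\le|X_t(\Pi)|+|X_t(\Pi^+)|+|X_t(\Pi^-)|+\tfrac12u^2\lambda_j .
\]
Take expectations, use \eqref{eq:L1}, and put $u=\sqrt{\Delta/\lambda_j}$. This gives
\[
\E|a_j|\le7\sqrt{\Delta/\lambda_j}\le Ct\sqrt\Delta/j .
\]
So the modes $j\le\tau$ contribute at most $C\sqrt{t\Delta}\log\tau$ to $\E\max|\gamma^1|$. By the Cauchy-Schwarz inequality and \eqref{eq:energy}, the remaining modes contribute at most
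\[
\sqrt{2/t}\,\Big(\sum_{j>\tau}\lambda_j^{-1}\Big)^{1/2}\Big(\E\int|\dot\gamma|^2\Big)^{1/2}\le C\frac{t}{\sqrt\tau}\le C\sqrt t .\qedhere
\]
\end{proof}

For the upper tail we try many routes lying in disjoint regions of space-time. This is a standard device; see for example \cite{GH}.

\begin{proof}[Proof of Proposition~\ref{uppertail}]
Again write $\Delta=\Delta(\tau)$.

\emph{Step one: fixed endpoints.} We show that, for $0<t\le\tau$,
\begin{equation}\label{eq:fixed}
\Prob\big(X_t>C\Delta\log^{11}\tau\big)\le2^{-\log^2\tau}.
\end{equation}
For $t\le4$ this follows from $X_t\le\mu t$. Otherwise, let $m$ be the largest integer with $2^m<t/2$, and cut $[0,t]$ at the times
\[
1,\,2,\,4,\dots,\,2^m,\ t-2^m,\dots,\,t-2,\,t-1 .
\]
There are $O(\log\tau)$ pieces. Those other than the first and the last will be called inner pieces. Put
\[
f(s)=\sqrt{\min(s,t-s)},\qquad G=\sqrt\Delta\,\log^3\tau,\qquad n=\lceil\log^2\tau\rceil .
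\]
For $1\le i\le n$, the $i$-th \emph{route} is the polygonal curve from $(0,0)$ to $(t,0)$ whose position at each cutting time $s$ is $iGf(s)\mathbf e$.

Consider an inner piece $[s,s']$, and let $f_*=\min(f(s),f(s'))$. Then $s'-s\le2f_*^2$. During this piece, different routes are at least $Gf_*$ apart. Hence the tubes of radius $Gf_*/3$ around them are disjoint.

Say that the piece of a route is \emph{successful} if its endpoints are joined, inside its tube, by a curve of excess at most $\Delta\log^2\tau$. This event depends only on the points in the tube. Apply Proposition~\ref{wander}, after a shear, and Markov's inequality to the minimizer between these endpoints. It leaves the tube with probability at most $C/\log^2\tau$, and its excess exceeds $\Delta\log^2\tau$ with probability at most $1/\log^2\tau$. So, for large $\tau$, all the inner pieces of a given route are successful with probability at least $\frac12$. These events are independent for different routes. With probability at least $1-2^{-n}$, some route has all its inner pieces successful.

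Concatenate the corresponding curves, using straight segments on the first and the last piece. Since $|f(s')-f(s)|^2\le s'-s$, each piece contributes at most
\[
\Delta\log^2\tau+\mu+\tfrac12n^2G^2\le C\Delta\log^{10}\tau
\]
to $X^0$, by \eqref{eq:Xv}. Summing over the pieces proves \eqref{eq:fixed}.

\emph{Step two: all endpoints.} By shear invariance and a union bound, with probability at least $1-e^{-c\log^2\tau}$ we have $X(z_1,z_2)\le C\Delta\log^{11}\tau$ for all integer points $z_1,z_2\in[-2\tau^B,2\tau^B]^{1+d}$ whose times differ by a positive amount at most $\tau$.

Let $z=(s,x)$ and $z'=(t,y)$ be as in the statement. If $t-s\le5$, then $X(z,z')\le5\mu$. Otherwise, choose integer points $z_1$ and $z_2$, with times in $[s+1,s+2)$ and $(t-2,t-1]$, whose positions are within $\sqrt d$ of the chord from $z$ to $z'$. Go straight from $z$ to $z_1$, follow a minimizer to $z_2$, and go straight to $z'$. By \eqref{eq:bend},
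\[
X(z,z')\le X(z_1,z_2)+C\le\Delta\log^{12}\tau
\]
for large $\tau$.
\end{proof}

\end{document}
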